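\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thm*}{Theorem}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}

\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}
\newcommand{\on}{\operatorname}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\LocSys}{\on{LocSys}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\QCoh}{\mathsf{QCoh}}
\newcommand{\Coh}{\mathsf{Coh}}
\newcommand{\IndCoh}{\mathsf{IndCoh}}
\newcommand{\ShvCat}{\mathsf{ShvCat}}
\newcommand{\Ind}{\mathsf{Ind}}
\newcommand{\Wh}{\mathsf{Wh}}
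\newcommand{\Bim}{\mathsf{Bim}}
\newcommand{\Mod}{\text{-}\mathsf{mod}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ld}{\check}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Iw}{\mathbf{I}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sP}{\mathsf{P}}
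\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fii}{\mathfrak{i}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}

\begin{document}

\title{On de Rham local geometric Langlands in depth zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the de Rham local geometric Langlands conjecture in depth zero for reductive groups with connected center, with no restriction on how the Langlands parameter varies. The Hecke category of \emph{all} $D$-modules on the enhanced affine flag variety is identified, monoidally and compatibly with Whittaker models, with ind-coherent sheaves on a Steinberg stack of logarithmic connections. This stack is not locally of finite type.

As a consequence, tempered categorical representations of depth zero are the same as sheaves of categories on the moduli of regular singular connections on the punctured disc. The proof exhibits both sides as one amalgam of coherent Hecke categories of finite type.
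\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Local geometric Langlands}

Fix an algebraically closed field $k$ of characteristic zero, and put $K=k((t))$ and $O=k[[t]]$. Let $G$ be a connected reductive group with dual group $\ld G$. The program of Frenkel and Gaitsgory \cite{FG} predicts that DG categories with a strong action of $G(K)$ correspond to categories over the moduli stack $\LocSys$ of $\ld G$-connections on $\Spec(K)$.

Raskin \cite{Ras} examined this stack and asked what a category over it ought to be. He also raised the doubt whether a correspondence exists at all beyond the formal neighborhood of the unipotent locus, since $\LocSys$ is neither algebraic nor locally of finite type. His examples show that these defects are already present for regular singular connections, as soon as the residue is allowed to move.

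In this paper we prove the correspondence over the whole regular singular locus. We first describe its two sides.

\subsection{The automorphic side}

Let $T\subset B\subset G$ be a maximal torus and a Borel subgroup, $\Iw\subset G(O)$ the corresponding Iwahori subgroup, and $\Iw^+$ its prounipotent radical. If $G(K)$ acts on $\sC$, we write $\sC^\natural$ for the weak $T$-invariants of $\sC^{\Iw^+}$. Passing to weak invariants for a torus loses no information. The functor $\sC\mapsto\sC^\natural$ is corepresented by $\sP=D(G(K)/\Iw^+)^{T,w}$, and it takes values in modules over
\[
\cH\coloneqq\sP^\natural=D(\Iw^+\backslash G(K)/\Iw^+)^{T\times T,w}.
\]
No holonomicity or monodromicity is imposed on these $D$-modules.

The functor $(-)^\natural$ commutes with colimits and with tensoring by DG categories \cite{Ber,Gai}, so its left adjoint $\sP\otimes_\cH-$ is fully faithful. We say that $\sC$ has \emph{depth zero} if it lies in the image. This is the precise sense in which $\sC$ is generated by its $\Iw^+$-invariants; compare \cite{Yang}.

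Let $\Iw^-\subset G(O)$ be the preimage of the opposite maximal unipotent subgroup $N^-$, and let $\psi$ be a nondegenerate character of $N^-$. The depth zero \emph{Whittaker model} is
\[
\Wh\coloneqq D(G(K)/\Iw^-,\psi).
\]
We call a depth zero category $\sC$ \emph{tempered} if every object of $\cH$ that acts by zero on $\Wh^\natural$ also acts by zero on $\sC^\natural$.

\subsection{The spectral side}

Write a connection as $d+\xi\,dt/t$ with $\xi\in\ld\fg((t))$. Then $\LocSys=\ld\fg((t))/\ld G(K)$ for the gauge action
\begin{equation}\label{eq:gauge}
g\cdot\xi=\on{Ad}_g(\xi)-t\tfrac{dg}{dt}g^{-1}.
\end{equation}
Let $\LocSys^{rs}\subset\LocSys$ consist of the families all of whose geometric fibers are regular singular. Let $\ld\Iw\subset\ld G(O)$ be the Iwahori subgroup and $\ld\fii$ its Lie algebra, and put
\[
\cY\coloneqq\ld\fii/\ld\Iw,\qquad \cZ\coloneqq\cY\underset{\LocSys}{\times}\cY,
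\]
where the action is \eqref{eq:gauge}. Thus $\cY$ classifies logarithmic connections on the disc with a Borel reduction at the origin that contains the residue. We define $\IndCoh(\cZ)$ and its convolution product in \S\ref{ss:coh}.

\subsection{Main results}

\begin{mainthm}
Suppose that $G$ has connected center.
\begin{enumerate}
\item There is an equivalence of monoidal DG categories
\[
\cH\simeq\IndCoh(\cZ).
\]
In particular, $G(K)$-categories of depth zero are equivalent to $\IndCoh(\cZ)$-modules.
\item The category $\Wh$ has depth zero, and it corresponds to the module $\QCoh(\cY)$.
\item The correspondence restricts to an equivalence
\[
\{\text{tempered $G(K)$-categories of depth zero}\}\simeq\ShvCat_{/\LocSys^{rs}}
\]
that sends $\Wh$ to $\QCoh_{/\LocSys^{rs}}$. Hence there is a monoidal equivalence
\[
D(\Iw^-,\psi\backslash G(K)/\Iw^-,\psi)\simeq\QCoh(\LocSys^{rs}).
\]
\end{enumerate}
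\end{mainthm}

\begin{rem}
The hypothesis covers $GL_n$ and all adjoint groups. It is used in \S\ref{ss:roots} and Lemma \ref{l:cyclic}. We prove nothing here about groups with disconnected center, or about irregular connections.
\end{rem}

\subsection{History}

For unipotent monodromy, (1) and (2) are the theorems of Bezrukavnikov \cite{Bez} and Arkhipov--Bezrukavnikov \cite{AB}. Dhillon--Li--Yun--Zhu \cite{DLYZ} describe the Hecke category at each fixed monodromy by Soergel bimodules. Dhillon and Taylor \cite{DT1,DT2} proved the Betti form of the correspondence, in which the monodromy varies over the dual torus and the spectral side has finite type. They deduce the form with restricted variation, and they list the de Rham form as an expected variant.

The de Rham form does not follow formally from these results. The exponential map is not algebraic, so the Betti and de Rham theories can only be compared one formal neighborhood at a time. The next example shows what such a comparison misses.

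\subsection{Example: $G=PGL_2$}\label{ss:example}

Let $e,h,f$ be the usual basis of $\ld\fg=\mathfrak{sl}_2$, and let $\lambda h/2$ be the diagonal part of the residue of $\xi\in\ld\fii$. The coefficient of $t^me$ in $\xi$, for $m\geq0$, can be gauged away unless $\lambda=-m$. That of $t^mf$, for $m\geq1$, can be gauged away unless $\lambda=m$. So every integer is a resonance, and no nonempty Zariski open subset of the $\lambda$-line avoids the resonances.

On the automorphic side, consider the family $k[\lambda][z^{\pm1}]z^{-\lambda}$ of $D$-modules on the $z$-line. Its fibers are the costandard objects $j_*$. It is not finitely generated, and the corresponding object of $\cH$ is not invertible, although each of its fibers is. The invertible objects come from its cyclic submodules. The one generated by $z^{-\lambda}$ has fiber $j_*$ at the integers $\lambda\geq1$ and fiber $j_!$ at the integers $\lambda\leq0$. This division of the integers into two half-lines matches the one above, and no single formal neighborhood detects it.

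\subsection{The method}

We axiomatize the structure that the two sides share: an action of the double affine braid group by invertible objects, a quadratic relation, a Soergel functor, and one vanishing statement. We then show that the axioms have only one solution.

For a subset $I$ of the affine Dynkin diagram of $\ld G$ that generates a finite group, let $L_I\subset\ld G(K)$ be the Levi factor of the corresponding parahoric. Let $\cZ_I$ be the ordinary Steinberg stack of its Lie algebra.

\begin{thm*}[Thms. \ref{t:colim}, \ref{t:aut} and \ref{t:spec}]
The category of compact objects of $\cH$ and the category $\Coh(\cZ)$ are both equivalent to $\colim_I\Coh(\cZ_I)$, the colimit being formed in monoidal DG categories.
\end{thm*}

Each $\cZ_I$ has finite type and sees finitely many resonances. The others arise in forming the colimit. To map out of the colimit we need a coherent system of monoidal functors. We obtain one by showing that, for each $I$, the space of admissible functors out of $\Coh(\cZ_I)$ is contractible.

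\subsection{}

Several ingredients come from earlier work. The use of tilting objects and a Soergel functor follows \cite{BY}, and \cite{Dod} on the coherent side. The target of our Soergel functor is Abe's category \cite{Abe}. We construct that functor on the automorphic side as in \cite{DLYZ}, from the geometry of \cite{HNY}, and on the spectral side from a family of connections containing that of \cite{FGr}. Tao and Travkin \cite{TT} present the affine Hecke category as a colimit over the Dynkin diagram of $G$; our colimit is over the diagram of $\ld G$, and our argument is different. The charts $\fl_I/L_I$ appear in analytic form in \cite{LN}. Finally, \S\ref{ss:duality} is a version of Cherednik's duality for double affine braid groups \cite[Ch. 3]{Mac}.

\subsection{Structure of this paper}

In \S\ref{s:hecke} we give the axioms and prove the contractibility statement. In \S\ref{s:gluing} we prove the colimit theorem. In \S\ref{s:aut} we verify the axioms for $\cH$, and in \S\S\ref{s:steinberg}--\ref{s:conn} we verify them for the $\cZ_I$ and for $\cZ$. In \S\ref{s:finale} we treat Whittaker models and temperedness.

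\subsection{Some conventions}

We work with $\infty$-categories, and functors and fiber products are derived. The symbol $\Hom$ denotes the complex of morphisms. Small DG categories are stable and idempotent complete, and to \emph{generate} one is to do so under cones, shifts and retracts. For cocomplete categories we also allow colimits. Monoidal products are written $*$ or by juxtaposition, and $\one$ is the unit. Quotients are sheafified, and an indscheme is regarded as the colimit of its terms in derived prestacks.

A \emph{geometric point} is a point over an algebraically closed extension of $k$. Our constructions commute with such extensions, so we treat geometric points as $k$-points. We use repeatedly that a complex of modules over a Noetherian ring vanishes if all its geometric fibers do.

\section{Hecke categories}\label{s:hecke}

\subsection{}

In this section we define Hecke categories. The main result, Theorem \ref{t:rigid}, says that a Hecke category attached to a finite Weyl group maps to any larger one in exactly one way.

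\subsection{Affine roots}\label{ss:roots}

Let $\Lambda=X_*(T)$ and $\ld\Lambda=X^*(T)$, and let $W$ be the Weyl group. Put $\fh=\ld\Lambda\otimes k=\on{Lie}(\ld T)$. Let $R$ be the ring of functions on $\fh$ and $F$ its fraction field. For a root $\alpha\in\ld\Lambda$ of $G$, the coroot $\ld\alpha$ is a linear function on $\fh$.

An \emph{affine root} is a function $a=\ld\alpha+m$ with $m\in\bZ$. It is positive if $m>0$, or if $m=0$ and $\alpha>0$. Let $S$ be the set of simple affine reflections of $\fh$, and let $a_s=\ld\alpha_s+m_s$ be the simple affine root of $s\in S$. For $J\subseteq S$ we have the subgroup $W_J$ and its set of affine roots $\Phi_J$. We call $J$ \emph{spherical} if $W_J$ is finite. The letter $I$ always denotes a spherical subset. Put
\[
\ld W=\ld\Lambda\rtimes W=W_S\rtimes\ld\Omega,\qquad \bW=\Lambda\rtimes\ld W,\qquad \bW_J=\Lambda\rtimes W_J,
\]
where $\ld\Omega$ is the subgroup of elements of length zero. We write $t_\mu\in\bW$ for $\mu\in\Lambda$. The group $\bW$ acts on $\fh$ and on $\ld V=\ld\Lambda\otimes\bR$ through $\ld W$, and on $V=\Lambda\otimes\bR$ through $\Lambda\rtimes W$.

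Connectedness of the center has two consequences. Every root takes the value $1$ on $\Lambda$. Moreover, $\ld\Omega$ is free abelian, and elements of $\ld W\setminus W_S$ have no fixed points in $\fh$.

Every point of $\fh$ is $W_J$-conjugate to one whose stabilizer in $W_J$ is $W_I$ for some $I\subseteq J$. This is standard for points of $\ld V$. In general, the fixed locus of the stabilizer is a rational affine subspace, and a generic real point of it has the same stabilizer.

\subsection{Braid groups}\label{ss:braid}

Let $\bB_J$ be the group generated by elements $T_s$ ($s\in J$) and $\theta_\mu$ ($\mu\in\Lambda$), subject to the braid relations among the $T_s$ and to
\begin{equation}\label{eq:bern}
\theta_\mu\theta_\nu=\theta_{\mu+\nu},\qquad T_s\theta_\mu=\theta_\mu T_s\ \text{ if }\alpha_s(\mu)=0,\qquad T_s\theta_{s\mu}T_s=\theta_\mu\ \text{ if }\alpha_s(\mu)=1.
\end{equation}
Put $\bB=\bB_S\rtimes\ld\Omega$. Reduced words define elements $T_w\in\bB$ for $w\in\ld W$. Setting $T_s^2=1$ in $\bB_J$ gives $\bW_J$, and we write $b\mapsto\bar b$ for the quotient map.

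For spherical $I$, the group $\bW_I$ is an extended affine Weyl group acting on $V$. Its base alcove $A_I$ is defined by $0<\alpha<1$ for all positive $\ld\alpha+m\in\Phi_I$. Call $\mu$ \emph{$I$-dominant} if $\alpha_s(\mu)\geq0$ for $s\in I$. The above is Bernstein's presentation of the braid group of $\bW_I$ \cite{vdL}, \cite[Ch. 3]{Mac}. So there are lifts $\nabla_w=\nabla^I_w\in\bB_I$ of the elements $w\in\bW_I$, multiplicative when lengths add, with $\nabla_w=T_w$ for $w\in W_I$ and $\nabla_{t_\mu}=\theta_\mu$ for $I$-dominant $\mu$.

Given $w\in\bW_I$, let $y\in W_I$ be such that $y^{-1}wA_I$ lies in the $I$-dominant chamber. Then $w=yt_\mu z^{-1}$ with $z\in W_I$ and $\mu$ $I$-dominant. Counting walls gives $\ell(w)=\ell(y)+\ell(t_\mu z^{-1})$ and $\ell(t_\mu)=\ell(t_\mu z^{-1})+\ell(z)$. Therefore
\begin{equation}\label{eq:nabla}
\nabla_w=T_y\theta_\mu T_z^{-1}.
\end{equation}

\subsection{The axioms}\label{ss:axioms}

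For $w\in\bW$, let $R_w$ be the bimodule $R$ with right action $m\cdot f=w(f)m$. Suppose that $b$ is an invertible object of a monoidal DG category and that $a$ is an endomorphism of $\one$. A \emph{tilting object for $(b,a)$} is an object $\Xi$ admitting exact triangles
\begin{equation}\label{eq:tilt}
\one\to\Xi\to b,\qquad b^{-1}\to\Xi\to\one
\end{equation}
for which the composite $\one\to\Xi\to\one$ lies in $k^\times a$.

\begin{defin}
A \emph{Hecke category of type $J$} is a small monoidal DG category $\cC$ with two additional data. The first is a homomorphism from $\bB_J$ to the group of isomorphism classes of invertible objects; we call these objects \emph{braids}. The second is a monoidal DG functor $\bV$ from $\cC$ to the derived category of $R$-bimodules. We require:
\begin{itemize}
\item[(H1)] $\End(\one)$ lies in degree $0$ and $\bV$ identifies it with $R$. For each braid, $\bV(b)\simeq R_{\bar b}$.
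\item[(H2)] For each $s\in J$ there is a tilting object for $(T_s,a_s)$.
\item[(H3)] The braids generate $\cC$.
\item[(H4)] Let $I\subseteq J$ be spherical and let $1\neq w\in\bW_I$. The fiber of $\Hom(\one,\nabla^I_w)$ at any geometric point $\lambda\in\fh$ lies in degrees $\geq0$. It is zero if no element of $\Phi_J\setminus\Phi_I$ vanishes at $\lambda$.
\end{itemize}
An \emph{extended Hecke category} is defined like one of type $S$, with $\bB$ in place of $\bB_S$.
\end{defin}

By (H3), all objects are dualizable. By (H1), $R\Mod$ embeds monoidally in $\Ind(\cC)$, and conjugation by a braid $b$ acts on it by $\bar b$. In particular, $\Hom(\one,b)$ is supported on the fixed locus of $\bar b$ in $\fh$.

\begin{rem}\label{r:h1}
An invertible complex of $R$-bimodules is a shift of $R$ twisted by an automorphism. So if $\bV$ is the identity on $R$ and conjugation by $b$ acts on $R$ by $\bar b$, then $\bV(b)\simeq R_{\bar b}[n]$ for some $n$. If in addition $b$ and $b^{-1}$ become isomorphic over $F$, then $n=0$. By (H2), this applies to $T_s$.
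\end{rem}

\begin{lem}\label{l:pbw}
A Hecke category of type $J$ is generated by the $T_w\theta_\mu$ with $w\in W_J$ and $\mu\in\Lambda$.
\end{lem}

\begin{proof}
Let $\cD$ be the subcategory they generate. By (H2), the pairs $\{\one,T_s\}$ and $\{\one,T_s^{-1}\}$ generate the same subcategory. One of $T_s^{\pm1}T_w$ equals $T_{sw}$, so $T_s^{\pm1}\cD\subseteq\cD$.

Let $\cD_s$ be generated by all $\theta_\nu$ and $T_s^{\pm1}\theta_\nu$. By \eqref{eq:bern}, it is stable under left multiplication by $\theta_\mu$ when $\alpha_s(\mu)\in\{0,\pm1\}$, and such $\mu$ generate $\Lambda$. So $\theta_\mu T_sT_w\in\cD_sT_w$ for all $\mu$, and induction on length gives $\theta_\mu\cD\subseteq\cD$. Thus $\cD$ contains all braids.
\end{proof}

\subsection{Graded bimodules}

The lattice $\Lambda$ acts trivially on $\fh$, so $\bV$ does not distinguish the $\theta_\mu$. We refine it following \cite{Abe}.

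Let $\Bim$ be the DG category of bimodules generated by the $R_w$. Write $\cC_F$ and $\Bim_F$ for the categories obtained by applying $F\otimes_R-$ to morphisms. They are the quotients by the ideals of torsion objects, and so are monoidal. Let $\Bim_F^{gr}$ be the semisimple category of finite complexes of $\bW$-graded bimodules whose component of degree $w$ is a sum of copies of $F\otimes_RR_w$. Put
\[
\Bim^{gr}\coloneqq\Bim\underset{\Bim_F}{\times}\Bim_F^{gr}.
\]
If two objects of $\Bim^{gr}$ lie in cohomological degree $0$, there are no negative Exts between them. The morphisms between them are the bimodule maps that respect the gradings over $F$.

In $\cC_F$ we have $T_s\simeq T_s^{-1}$, so a braid $b$ depends there only on $\bar b$. If $\bar b\neq1$, then $F\otimes\Hom(\one,b)=0$. For $\bar b\notin\Lambda$ this follows from supports, and for $\bar b\in\Lambda$ it is (H4) with $I=\emptyset$. So $\cC_F$ is semisimple, with simple objects indexed by the $\bar b$. Its isotypic decomposition lifts $\bV$ to a monoidal functor
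\[
\bV:\cC\to\Bim^{gr}.
\]

\subsection{Bott--Samelson objects}

Let $\cC$ have type $J$, and fix $I\subseteq J$. A simple reflection $r$ of $\bW_I$ acts on $\fh$ as the reflection in a root $a_r\in\Phi_I$. Since roots take the value $1$ on $\Lambda$, we can write $r=wsw^{-1}$ with $s\in I$ and $w\in\bW_I$, and we may assume $\ell(ws)>\ell(w)$. Then $\nabla_r=\nabla_wT_s\nabla_w^{-1}$. So a tilting object $\Xi_r$ for $(\nabla_r,a_r)$ exists.

Let $\cT_I(\cC)\subseteq\cC$ be the full subcategory of products of such tilting objects (all choices being allowed) and of braids $\nabla_\omega$ with $\ell(\omega)=0$. Dualizing \eqref{eq:tilt} shows that $\cT_I(\cC)$ is closed under duals.

Every object of $\cT_I(\cC)$ is a successive extension of objects $\nabla_w$. Indeed, $\Xi_r\nabla_w$ is an extension of $\nabla_w$ and $\nabla_{rw}$: use the first triangle of \eqref{eq:tilt} if $rw>w$, and the second otherwise.

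Applying $\bV$ to \eqref{eq:tilt} identifies $\bV(\Xi_r)$ with a fiber product of surjections $R\to R/a_r\leftarrow R_r$. The units of $R/a_r$ are scalars, so this is the usual Soergel bimodule, graded in degrees $1$ and $r$. Hence the essential image of $\cT_I(\cC)$ in $\Bim^{gr}$ does not depend on $\cC$.

\begin{prop}\label{p:struktur}
For $\cF,\cG\in\cT_I(\cC)$, the complex $\Hom(\cF,\cG)$ lies in degrees $\geq0$, and $\bV$ induces an isomorphism on $H^0$. If $J=I$, the complex lies in degree $0$.
\end{prop}

\begin{proof}
By duality we may assume $\cF=\one$. Put $C=\Hom(\one,\cG)$ and $M=\bV(\cG)$. The last assertion follows from the filtration of $\cG$ by the $\nabla_w$, together with (H1) and (H4). In general these show that all fibers of $C$ lie in degrees $\geq0$.

\step{1}
Tensor $C$ with the Cousin resolution of $R$. The injective hull of $R/\fp$ is a union of successive extensions of the residue field at $\fp$. So the term of height $n$ contributes in degrees $\geq n$. It follows that $C$ lies in degrees $\geq0$, that $H^0(C)$ is torsion free, and that $H^0(C)$ is the intersection of its localizations at the primes of height one.

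The left $R$-module $M$ is free. Let $M^1\subseteq M$ consist of the elements lying in the component of $F\otimes M$ indexed by $1\in\bW$. We must show that $H^0(C)\to M^1$ is bijective. This holds over $F$, so it suffices to prove it after localizing at a prime $\fp$ of height one.

\step{2}
Suppose that $\fp$ is generated by an element of $\Phi_I$. By (H4), $\Hom(\one,\nabla_w)_\fp=0$ for $w\neq1$. So $C_\fp\to M_\fp$ is a filtered map whose graded pieces are isomorphisms $R_\fp\to R_\fp$ or maps $0\to R_\fp$. Its cokernel is torsion free, and therefore its image is $M^1_\fp$.

\step{3}
Otherwise, $\fp$ does not contain the $W_I$-invariant function $d=\prod_{a\in\Phi_I}a$. After inverting $d$, each $\Xi_r$ splits as $\one\oplus\nabla_r$, and a braid in $\bB_I$ depends only on its image in $\bW_I$. So $\cG$ becomes a direct sum of objects $\nabla_w$. The claim is clear for $\nabla_1$. For $w\neq1$ both sides vanish, since $H^0\Hom(\one,\nabla_w)$ is both torsion and torsion free.
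\end{proof}

\subsection{Rigidity}

Let $\cC$ and $\cC'$ have types $J\subseteq J'$. A \emph{morphism} $\cC\to\cC'$ is a monoidal DG functor over $\Bim^{gr}$ that preserves the isomorphism class of each braid in $\bB_J$.

\begin{thm}\label{t:rigid}
If $\cA$ has spherical type $I$ and $\cC$ has type $J\supseteq I$, then the space of morphisms $\cA\to\cC$ is contractible.
\end{thm}

\begin{proof}
The subcategory $\cT_I(\cA)$ generates $\cA$, by \eqref{eq:tilt} and (H3), and its Hom complexes lie in degree $0$. So $\cA$ is the category of perfect modules over $\cT_I(\cA)$. A monoidal DG functor out of $\cA$ is then the same as a $k$-linear monoidal functor out of $\cT_I(\cA)$. Such a functor only involves the truncations $\tau^{\leq0}$ of the Hom complexes of its target.

A morphism sends $\cT_I(\cA)$ into $\cT_I(\cC)$. By Proposition \ref{p:struktur}, after this truncation $\bV$ identifies both categories with the same full subcategory of $\Bim^{gr}$. So the space of monoidal functors $\cA\to\cC$ over $\Bim^{gr}$ that send $\cT_I(\cA)$ into $\cT_I(\cC)$ is contractible.

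Such a functor preserves the isomorphism classes of the $\nabla_\omega$ and the $\Xi_r$, because $\bV$ detects them. It also preserves $\nabla_r$, which is the cone of any generator of the free rank one module $H^0\Hom(\one,\Xi_r)$. The $\nabla_\omega$ and $\nabla_r$ generate $\bB_I$, so the functor is a morphism.
\end{proof}

\section{Gluing}\label{s:gluing}

\subsection{}

In this section we show that there is only one extended Hecke category.

For each spherical $I$, choose a Hecke category $\cA_I$ of type $I$. They exist by Theorem \ref{t:spec}, whose proof does not use this section. By Theorem \ref{t:rigid}, the $\cA_I$ form a diagram indexed by the poset of spherical subsets. Every Hecke category of type $S$ is a cocone on this diagram in a unique way.

\begin{thm}\label{t:colim}
Let $\cC$ be a Hecke category of type $S$, and let $\cE=\colim_I\cA_I$ in small monoidal DG categories. Then $\cE\to\cC$ is an equivalence.
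\end{thm}

Now that a functor exists, we may test it one orbit in $\fh$ at a time. The proof occupies \S\S\ref{ss:local}--\ref{ss:colim-pf}.

\subsection{Localization at an orbit}\label{ss:local}

For $x\in\fh(k)$, let $k_x$ be the residue field and let $e_x\in R\Mod$ be the local cohomology of $R$ at $x$. These are orthogonal idempotents with maps $e_x\to R$. In a Hecke category $\cC$ of type $J$ we have $b\,e_x\simeq e_{\bar bx}\,b$. Put $\cC_x=e_x\Ind(\cC)e_x$, a monoidal category with unit $e_x$.

For a $W_J$-stable subset $o\subseteq\fh(k)$, put $e_o=\bigoplus_{x\in o}e_x$. Let $\cC\Mod_o$ be the category of cocomplete $\cC$-modules on which $e_o\to\one$ acts invertibly. It is the product of the corresponding categories for the orbits in $o$.

If $o$ is the orbit of $x$, then
\begin{equation}\label{eq:morita}
\cC\Mod_o\simeq\cC_x\Mod,\qquad\sM\mapsto e_x\sM.
\end{equation}
Indeed, this functor is conservative because braids permute the summands $e_y\sM$ transitively. It commutes with colimits and tensor products, and it is corepresented by $\Ind(\cC)e_x$. So the Barr--Beck theorem applies.

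\begin{lem}\label{l:local}
Suppose that the stabilizer of $x$ in $W_J$ is $W_I$. Let $\cA$ have type $I$, and let $\cA\to\cC$ be a monoidal functor that preserves braids and is the identity on $R$. Then $\cA_x\to\cC_x$ is an equivalence.
\end{lem}

\begin{proof}
The objects $k_x*\nabla_w$, for $w\in\bW_I$, are compact generators of $\cA_x$, and their images are compact. By duality, full faithfulness reduces to comparing $\Hom(\one,k_x*\nabla_w)$ in the two categories. By (H1) and (H4), this is $k_x$ for $w=1$ and zero otherwise in both.

By Lemma \ref{l:pbw}, $\cC_x$ is generated by the $e_xT_w\theta_\mu e_x$. These vanish unless $w\in W_I$, so the functor is essentially surjective.
\end{proof}

\subsection{A limit over a chamber}

Fix a $W_S$-orbit $o$, and choose $x\in o$ with stabilizer $W_I$. The \emph{facets} of $\ld V$, taken modulo its $W$-invariant subspace, are the polytopes $wF_J$ with $w\in W_S$ and $J$ spherical. Here $F_J$ is the face of the fundamental alcove on which exactly the $a_s$ with $s\in J$ vanish.

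Let $Q$ be the poset of facets contained in the chamber $\{a_s\geq0 : s\in I\}$. The assignment $wF_J\mapsto(J,W_Jw^{-1}x)$ identifies $Q$ with the set of pairs of a spherical $J$ and a $W_J$-orbit in $o$. Put
\[
\sM(wF_J)\coloneqq\cA_J\Mod_{W_Jw^{-1}x}.
\]
If $P'$ is a face of $P$, restriction followed by projection gives a functor $\sM(P')\to\sM(P)$. An action of $\cE$ is a compatible system of actions of the $\cA_J$, so
\begin{equation}\label{eq:limQ}
\cE\Mod_o=\lim_J\cA_J\Mod_o=\lim_{P\in Q}\sM(P).
\end{equation}

\begin{lem}\label{l:collapse}
The projection $\lim_Q\sM\to\sM(F_I)$ is an equivalence.
\end{lem}

\begin{proof}
\step{1}
We claim that $\sM(P')\to\sM(P)$ is an equivalence if $P$ and $P'$ have the same stabilizer in $W_I$. Let $J\subseteq J'$ be their types. The hypothesis says that a point $y$ of the $W_J$-orbit attached to $P$ has the same stabilizer in $W_J$ and in $W_{J'}$. Choose $y$ so that this stabilizer is $W_{I'}$ with $I'\subseteq J$. By Lemma \ref{l:local}, $(\cA_{I'})_y$ maps by an equivalence to both $(\cA_J)_y$ and $(\cA_{J'})_y$. Now apply \eqref{eq:morita}.

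\step{2}
List the alcoves $wF_\emptyset$ of the chamber in order of nondecreasing length. Let $Q_n$ be the set of faces of the first $n$ of them.

The poset $Q_1$ consists of the $F_J$. By Step 1, $\sM(F_J)\to\sM(F_{J\cap I})$ is an equivalence. So $\sM|_{Q_1}$ is right Kan extended from the $F_J$ with $J\subseteq I$, and its limit is $\sM(F_I)$. It remains to show that $\lim_{Q_n}\sM\to\lim_{Q_{n-1}}\sM$ is an equivalence for $n>1$.

\step{3}
Let $wF_\emptyset$ be the $n$th alcove, and let $D=\{s\in S: wa_s<0\}$, a nonempty set. Then $Q_n\setminus Q_{n-1}$ consists of the $wF_J$ with $J\cap D=\emptyset$.

Take a component of the Dynkin diagram that meets $D$. A positive combination of its simple affine roots is the constant $1$. So for some $t$ in this component, $wa_t$ is positive at a chosen point of $F_I$. Then $t\notin D$ and $wa_t\notin\Phi_I$. The new facets therefore come in pairs
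\[
P=wF_J,\qquad P'=wF_{J\cup\{t\}},\qquad J\cap(D\cup\{t\})=\emptyset.
\]

The two members of a pair have the same stabilizer in $W_I$. Indeed, the stabilizer of $P'$ is generated by the $s\in I$ for which $a_s$ vanishes on $P'$. Such an $a_s$ is a sum of positive roots $wa_j$, with $j\in J\cup\{t\}$ in a single component. Being simple, it equals one of them, and $j\neq t$. So it vanishes on $P$.

\step{4}
Remove the pairs in order of increasing $|J|$. When the turn of $(P,P')$ comes, $P$ is the only remaining facet with $P'$ as a proper face. By Steps 1 and 3, $\sM$ is right Kan extended from the complement of $P'$, so removing $P'$ does not change the limit. The remaining proper faces of $P$ form the boundary of a polytope with one maximal open face removed, which is contractible. By cofinality, removing $P$ does not change the limit either.
\end{proof}

\subsection{Proof of Theorem \ref{t:colim}}\label{ss:colim-pf}

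The composite $\cC\Mod_o\to\cE\Mod_o\to\sM(F_I)$ is an equivalence by Lemma \ref{l:local} and \eqref{eq:morita}. The second functor is an equivalence by \eqref{eq:limQ} and Lemma \ref{l:collapse}. So the first is one as well.

The category $\cE$ is generated by products of braids from the $\cA_J$, and these commute with $e_o$. So $\Ind(\cE)e_o$ lies in $\cE\Mod_o$, where it corepresents the forgetful functor. The same is true for $\cC$. Hence $\Ind(\cE)e_o\to\Ind(\cC)e_o$ is an equivalence.

For $\cF,\cG\in\cE$, let $C$ be the cone of $\Hom_\cE(\cF,\cG)\to\Hom_\cC(\cF,\cG)$. Applying the above to $\cF*k_y$ and $\cG*k_y$ gives $C\otimes_Rk_y^\vee\otimes_Rk_y=0$ for each geometric point $y$. So $C=0$, and $\cE\to\cC$ is fully faithful. It is essentially surjective by (H3). \qed

\subsection{}

We now account for $\ld\Omega$.

\begin{cor}\label{c:unique}
Any two extended Hecke categories are monoidally equivalent, compatibly with $\bV$ and with the braids.
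\end{cor}

\begin{proof}
Let $\cC$ be extended, and let $\cC^\circ$ be the subcategory generated by $\bB_S$. It is a Hecke category of type $S$. Since $\ld W\setminus W_S$ acts without fixed points, $\cC=\bigoplus_{\omega\in\ld\Omega}\cC^\circ\omega$.

By (H1), the braid $\omega$ together with an isomorphism $\bV(\omega)\simeq R_\omega$ is unique up to contractible choice. So $\ld\Omega\to\Bim^{gr}$ lifts to a monoidal functor $\ld\Omega\to\cC$. Conjugation makes $\cC^\circ\to\Bim^{gr}$ equivariant for $\ld\Omega$, and $\cC=\cC^\circ\rtimes\ld\Omega$.

Now let $\cC_1$ and $\cC_2$ be extended. By Theorems \ref{t:rigid} and \ref{t:colim}, the space of morphisms $\cC_1^\circ\to\cC_2^\circ$ is contractible and consists of equivalences. The group $\ld\Omega$ acts on this space, so there is a homotopy fixed point. This is an equivariant equivalence, and it extends to the crossed products.
\end{proof}

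\section{The automorphic side}\label{s:aut}

\subsection{}

The goal of this section is the following result.

\begin{thm}\label{t:aut}
The category $\cH$ is compactly generated, and its compact objects form an extended Hecke category.
\end{thm}

The main task is to construct the braids, along the lines of \S\ref{ss:example}.

\subsection{Strata and fibers}\label{ss:fibers}

The Iwahori double cosets are indexed by $\Lambda\rtimes W=\bW/\ld\Lambda$. On each of them, our category of $D$-modules is equivalent to $D(T)^{T\times T,w}=\bigoplus_{\ld\Lambda}R\Mod$. We label the free rank one generators as $\delta_w$, $w\in\bW$, so that the right action of $f\in R$ on $\delta_w$ equals the left action of $w(f)$. The unit is $\delta_1$. It is compact, and $\End(\one)=R$. Convolution preserves coherent objects, because $R$ is regular and the affine flag variety is ind-proper.

For a geometric point $\lambda\in\fh$, let $\sC^{\Iw,\lambda}$ denote the $\lambda$-twisted invariants, with its forgetful functor to $\sC^\natural$. Let $j$ be a $D$-module on $\Iw\backslash G(K)/\Iw$ with left twist $\lambda$ and right twist $\lambda'$. We say that $\cF\in\cH$ \emph{has fiber $j$ at $\lambda$} if the $\lambda'$-twisted $D$-module $\cF\otimes_Rk_{\lambda'}$ on $G(K)/\Iw$ is obtained from $j$ by weakening the left equivariance. Equivalently, the forgetful functors intertwine the action of $\cF$ with $j:\sC^{\Iw,\lambda'}\to\sC^{\Iw,\lambda}$, naturally in $\sC$. So fibers multiply under convolution.

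\begin{lem}\label{l:unit}
A coherent object $\cF\in\cH$ whose fiber at each $\lambda$ is the unit is isomorphic to $\one$.
\end{lem}

\begin{proof}
The $!$-restrictions of $\cF$ to the strata have components in $R\Mod$, indexed by $w\in\bW$. For $w\neq1$ these have vanishing geometric fibers, so they vanish. Thus $\cF=\one\otimes_RM$, where $M$ is perfect and each of its fibers is a line in degree $0$. Hence $M\simeq R$.
\end{proof}

Let $A\subset V$ be the alcove of $\Iw$, and let $\Sigma\subset\Lambda\rtimes W\subset\bW$ be the set of reflections in its walls. For $\sigma\in\Sigma$, let $\alpha_\sigma$ be the gradient of the corresponding simple affine root of $G$.

We use the usual properties of the twisted standard and costandard objects $j_{w,!}$ and $j_{w,*}$; see \cite{LY,DLYZ}. Each family is multiplicative when lengths add, and $j_{w,!}$ is inverse to $j_{w^{-1},*}$. Convolution with $j_{w,!}$ is left $t$-exact. Finally, $j_{\sigma,!}=j_{\sigma,*}$ if $\ld\alpha_\sigma(\lambda)\notin\bZ$.

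\subsection{Rank one}

Let $\sigma\in\Sigma$ and $\ld\alpha=\ld\alpha_\sigma$. The closure of the stratum of $\sigma$ in $G(K)/\Iw$ is a $\bP^1$. The negative root subgroup gives a coordinate $z$ that vanishes at the closed stratum, and trivializes the $T$-torsor over this chart. By the Bruhat decomposition in $SL_2$, the $*$-extension of $\delta_\sigma$ is $R[z^{\pm1}]z^{\pm\ld\alpha}$ on the chart. The sign is independent of $\sigma$. We choose the sign of the identification $\End(\one)=R$ so that the exponent is $-\ld\alpha$, with $R$ acting on the left.

For $c\in\bR\setminus\bZ$, let $E_\sigma^c\in\cH$ be the subobject that equals $\delta_\sigma$ on the open stratum and is generated on the chart by $z^{\lfloor c\rfloor-\ld\alpha}$. It is coherent. On the chart it is $(D\otimes R)/(z\partial_z-\lfloor c\rfloor+\ld\alpha)$, which is flat over $R$. We read off two properties.
\begin{itemize}
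\item[(a)] If $\ld\alpha(\lambda)$ is an integer, the fiber of $E^c_\sigma$ at $\lambda$ is $j_{\sigma,*}$ for $\ld\alpha(\lambda)>c$, and $j_{\sigma,!}$ for $\ld\alpha(\lambda)<c$. At other points it is $j_{\sigma,*}=j_{\sigma,!}$.
\item[(b)] For $m\in\bZ$, we have $E_\sigma^{m+1/2}\subset E_\sigma^{m-1/2}$. The quotient is $R/(\ld\alpha-m)*\delta_\nu$ for some $\nu\in\ld\Lambda$.
\end{itemize}

\subsection{A cocycle}

Call $u\in V$ \emph{generic} if no root is integral on it, and $v\in\ld V$ \emph{generic} if no coroot is. A root $\alpha$ \emph{separates} $u$ and $u'$ if an integer lies between $\alpha(u)$ and $\alpha(u')$. It \emph{separates} $v$ and $v'$ if an integer lies between $\ld\alpha(v)$ and $\ld\alpha(v')$. Fix $u_0\in A$, and fix $v_0$ in the fundamental alcove of $\ld V$.

For generic $v$, put $E(\sigma,v)=E_\sigma^{\ld\alpha_\sigma(v)}$ for $\sigma\in\Sigma$. If $g\in\bW$ stabilizes $A$, its stratum is closed and we put $E(g,v)=\delta_g$. For a word $w=x_1\cdots x_n$ in letters of these two kinds, put
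\[
E(w,v)=E(x_1,v)*E(x_2,x_1^{-1}v)*\cdots*E(x_n,(x_1\cdots x_{n-1})^{-1}v).
\]
The word defines a gallery from $A$ to $wA$. By (a), the fiber of $E(w,v)$ at $\lambda$ is a product with one factor for each wall crossed, given by the following rule.
\begin{quote}
$(\star)$ Suppose a wall is crossed in the direction in which its root $\beta$ increases, and $\ld\beta(\lambda)\in\bZ$. The factor is costandard if $\ld\beta(v)>\ld\beta(\lambda)$, and standard otherwise. If $\ld\beta(\lambda)\notin\bZ$, the factor is both.
\end{quote}

\begin{prop}\label{p:cocycle}
The object $E(w,v)$ is invertible, and its isomorphism class depends only on $w\in\bW$ and $v$. Moreover:
\begin{enumerate}
\item $E(w,v)*E(w',w^{-1}v)\simeq E(ww',v)$.
\item $E(w,v)\simeq E(w,v')$ if no root separates both $u_0,wu_0$ and $v,v'$.
\item The fibers of $E(w,v)$ lie in cohomological degrees $\geq0$.
\item The objects $E(w,v_0)$ are compact generators of $\cH$.
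\end{enumerate}
\end{prop}

\begin{proof}
Fix $\lambda$. A $\mathbb Q$-linear map $k\to\bR$ with $1\mapsto1$ sends $\lambda$ to a point $\lambda_\bR\in\ld V$, and $\ld\beta(\lambda_\bR)=\ld\beta(\lambda)$ whenever the latter is an integer. Move $v$ within its alcove so that $v-\lambda_\bR$ is regular. By $(\star)$, we may take each factor to be costandard exactly when $\ld\beta(v-\lambda_\bR)>0$.

These $\beta$ form a positive system. Choose an alcove $pA$, with $p\in\Lambda\rtimes W$, on which they are all very negative. Then a factor is costandard exactly when the corresponding step leads away from $pA$. Induction along the gallery shows that the fiber is $j_{p,!}*j_{p^{-1}w,*}$. This proves (3).

If $w=1$, all fibers are units, so $E(w,v)\simeq\one$ by Lemma \ref{l:unit}. This gives invertibility, independence of the word, and (1). For (2), use a minimal gallery. Such a gallery also shows that $E(w,v_0)$ is supported on the closure of the stratum of $w$ and restricts to $\delta_w$ on that stratum. So these objects generate, by induction on strata. They are compact because they are invertible and $\one$ is compact.
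\end{proof}

\subsection{Duality}\label{ss:duality}

We now exchange the roles of $V$ and $\ld V$, computing with isomorphism classes. Put $f(g)=E(g,v_0)$. For $w\in\bW$ and generic $u\in V$, choose $g\in\bW$ with $u\in gA$, and define
\[
\ld E(w,u)\coloneqq f(g)\,f(w^{-1}g)^{-1}.
\]

\begin{lem}\label{l:dual}
This is independent of $g$. We have $\ld E(w,u)\,\ld E(w',w^{-1}u)=\ld E(ww',u)$. If no root separates both $u,u'$ and $v_0,wv_0$, then $\ld E(w,u)=\ld E(w,u')$.
\end{lem}

\begin{proof}
Suppose $u'\in ghA$. Then $f(gh)=f(g)E(h,g^{-1}v_0)$ and $f(w^{-1}gh)=f(w^{-1}g)E(h,g^{-1}wv_0)$. Under the hypothesis of the last assertion, the two factors $E(h,-)$ agree by Proposition \ref{p:cocycle}(2). This proves the last assertion, and the case $u'=u$ proves the first. The cocycle identity follows from the definition.
\end{proof}

We define the braids by
\[
\theta_\mu=\ld E(t_\mu,u),\qquad\omega=\ld E(\omega,u)\ \ (\omega\in\ld\Omega),\qquad T_s=\ld E(s,u)\ \text{ for }0<\alpha_s(u)<1.
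\]
By Lemma \ref{l:dual} these do not depend on $u$. Indeed, $t_\mu$ and $\omega$ preserve the alcove of $v_0$, and only $\pm\alpha_s$ separate $v_0$ and $sv_0$.

We check the relations of $\bB$. If $u\in A_I$ and $y=s_1\cdots s_n\in W_I$ is reduced, the cocycle identity gives $\ld E(y,u)=T_{s_1}\cdots T_{s_n}$. This proves the braid relations. If $\alpha_s(\mu)=1$ and $0<\alpha_s(u)<1$, then
\[
\theta_\mu=\ld E(s,u)\,\ld E(t_{s\mu},su)\,\ld E(s,su-s\mu)=T_s\theta_{s\mu}T_s,
\]
because $\alpha_s(su-s\mu)=1-\alpha_s(u)$. The remaining relations are immediate from the cocycle identity.

For any generic $u$, choose $\mu$ with $0<\alpha_s(u-\mu)<1$. Then $\ld E(s,u)=\theta_\mu T_s\theta_{-s\mu}$. So every $\ld E(w,u)$ is a braid. In particular $f(w)=\ld E(w,wu_0)$ is a braid, and Proposition \ref{p:cocycle}(4) gives (H3).

\subsection{Verification of (H2) and (H4)}

Let $w=yt_\mu z^{-1}\in\bW_I$ be as in \eqref{eq:nabla}. Let $u\in A_I$ be generic, with $u\in gA$. Then
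\begin{equation}\label{eq:conj}
\nabla_w=\ld E(y,u)\,\ld E(w^{-1}y,u)^{-1}=f(g)\,E(g^{-1}wg,\,g^{-1}yv_0)\,f(g)^{-1}.
\end{equation}
So the fiber of $\Hom(\one,\nabla_w)$ at $\lambda$ is a summand of the costalk, at the unit stratum, of a fiber of $E(g^{-1}wg,g^{-1}yv_0)$. It lies in degrees $\geq0$ by Proposition \ref{p:cocycle}(3).

Now suppose $w\neq1$, and that every affine root vanishing at $\lambda$ lies in $\Phi_I$. By supports, we may assume $w\lambda=\lambda$. Transport by $g$, and apply $(\star)$ to a minimal gallery from $u$ to $wu$, with $v=yv_0$. The only walls that matter have a root $\beta$ with $a=\ld\beta-\ld\beta(\lambda)\in\Phi_I$. Choose the sign of $\beta$ so that $y^{-1}a$ is positive. Then $\beta(wu)>0$ and $|\beta(u)|<1$, so the wall is crossed with $\beta$ increasing. Also $a(yv_0)>0$. Thus all factors are costandard, and so is their product. It lives on a stratum other than the unit one, since $\bW_I$ acts faithfully on $V$. Its costalk therefore vanishes. This proves (H4).

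For (H2), take $I=\{s\}$ and $w=y=s$, and choose $gA$ to have $\alpha_s=0$ as a wall. Then $r=g^{-1}sg$ acts on $V$ as some $\sigma\in\Sigma$, and $g^{-1}a_s=\ld\alpha_\sigma-m$ for some integer $m$. Call this function $a$. For $v=g^{-1}sv_0$ we have $-1<a(v)<0$. So (b) gives an exact triangle
\[
E(r,v)^{-1}=E(r,rv)\to E(r,v)\to R/a.
\]
No twist by $\ld\Lambda$ occurs in the last term, since $r$ fixes the hyperplane $a=0$ pointwise. The fiber product of $E(r,v)$ and $\one$ over $R/a$ is a tilting object for $(E(r,v),a)$. Conjugating by $f(g)$ gives (H2), by \eqref{eq:conj}.

\subsection{The Soergel functor}\label{ss:soergel}

It remains to construct $\bV$. The following lemma is used on both sides.

\begin{lem}\label{l:cyclic}
Let $H$ be $G$ or $\ld G$, with maximal torus $T_H$. Let $e\in\on{Lie}(H)[t]$ be a sum of nonzero root vectors, one for each simple affine root. The length zero subgroup of the extended affine Weyl group of $H$ lifts to a subgroup of $N_H(T_H)(k[t^{\pm1}])$ that centralizes $e$.
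\end{lem}

\begin{proof}
By \cite[\S\S6--7]{Kos}, $e$ is regular semisimple, and two such sums are $T_H(k)$-conjugate if all invariant polynomials agree on them. So each element of length zero has a lift that centralizes $e$. These lifts form an extension of the length zero subgroup by the center of $H(k)$. The extension is commutative, because it lies in a torus. It splits: for $G$ the kernel is divisible, and for $\ld G$ the quotient is free.
\end{proof}

Let $\bN^-\subset G[t^{-1}]$ be the preimage of $N^-$. Pairing with $e$ gives a character of $\bN^-$ that is nontrivial on each negative simple affine root subgroup. We choose $e$ so that this character extends $\psi$. Let $\Omega$ be the lift from Lemma \ref{l:cyclic}, and extend the character trivially to $\bN^-\rtimes\Omega$.

Consider the $G(K)$-category $D(G(K)/\bN^-\rtimes\Omega,\psi)$. Its $\Iw^+$-invariants are twisted $D$-modules on a stack of bundles on $\bP^1$, stratified by the Birkhoff decomposition. An element of positive length conjugates some negative simple root subgroup into $\Iw^+$, so its stratum carries no such $D$-modules. The open stratum is $T$. Hence
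\[
D(G(K)/\bN^-\rtimes\Omega,\psi)^\natural=D(T)^{T,w}=R\Mod.
\]
The action of $\cH$ on this category defines $\bV$, which is the identity on $R$. The $\delta_g$ with $gA=A$ act by translations and twists by characters, so they act $t$-exactly. The object $E_\sigma^c$ is isomorphic over $F$ to its inverse $E_\sigma^{-c}$. So Remark \ref{r:h1} gives (H1), and Theorem \ref{t:aut} is proved.

\section{Steinberg stacks of finite type}\label{s:steinberg}

\subsection{}

In this section we recall the braids in $\Coh(\cZ_I)$, and prove the vanishing statement behind (H4) on the spectral side.

Let $L_I\subset\ld G(K)$ be the reductive group generated by $\ld T$ and the root subgroups for $\Phi_I$. Let $B_I$ be its positive Borel subgroup. These act on their Lie algebras by \eqref{eq:gauge}. A point of $\fh$ on which $\Phi_I$ vanishes is fixed, and taking it as the origin turns this action into the adjoint one. Put
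\[
\cY_I=\fb_I/B_I,\qquad\cZ_I=\cY_I\underset{\fl_I/L_I}{\times}\cY_I.
\]
The category $\Coh(\cZ_I)$ is monoidal under convolution, with unit $\cO_\Delta$. The projection $\cY_I\to\fh$ gives a map $R\to\End(\one)$. Let $\cO(\mu)$ be the line bundle attached to the character $-\mu$ of $B_I$. Let $Z_w\subset\cZ_I$ be the reduced closure of the locus of relative position $w\in W_I$.

\subsection{Braids}\label{ss:BR}

\begin{thm}[Bezrukavnikov--Riche {\cite[\S\S1--2]{BR}}]\label{t:BR}
The assignments $T_s\mapsto\cO_{Z_s}$ and $\theta_\mu\mapsto\cO_\Delta(\mu)$ define a homomorphism from $\bB_I$ to the isomorphism classes of invertible objects of $\Coh(\cZ_I)$. For $w\in W_I$, it sends $T_w$ to $\cO_{Z_w}$. The stack $Z_w$ is Cohen--Macaulay, and $T_w^{-1}$ goes to the dualizing sheaf of $Z_{w^{-1}}$, placed in degree $0$.
\end{thm}

In \cite{BR} the group is simply connected, and the relations are isomorphisms of equivariant kernels on the square of the Grothendieck--Springer resolution. The general group is handled by a central isogeny. Each relation identifies an object with a sheaf in degree $0$, so it already holds on the closed subscheme that defines $\cZ_I$.

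Each Bruhat stratum of $\cZ_I$ is smooth over $\fh$, of relative dimension independent of the stratum. Since $Z_w$ is Cohen--Macaulay, it follows that $T_w$ is flat over $R$.

For $s\in I$, let $p$ be the map from $\cY_I$ to the analogous quotient for the minimal parabolic of $s$. Its relative dualizing complex is trivial. Let $\Xi_s$ be the structure sheaf of the fiber product of $p$ with itself, so that convolution with $\Xi_s$ is $p^*p_*=p^!p_*$. This fiber product is $\Delta\cup Z_s$. Near the diagonal it has the equation $z(a_s+cz)=0$, where $z$ is a coordinate on $\bP^1$ and $c$ is a coordinate on the root space of $a_s$.

The ideal of $Z_s$ is generated by $(a_s\otimes1+1\otimes a_s)/2$ and is isomorphic to $\cO_\Delta$. The ideal of $\Delta$ is the dualizing sheaf of $Z_s$. So $\Xi_s$ is a tilting object for $(T_s,a_s)$, and $\one\to\Xi_s$ is the unit of the adjunction $(p_*,p^!)$.

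\subsection{A weight estimate}

\begin{prop}\label{p:weights}
In $\Coh(\cZ_I)$ we have $\End(\one)=R$. If $w\in W_I$, $\mu$ is $I$-dominant, and $(\mu,w)\neq(0,1)$, then $\Hom(\one,\theta_\mu T_w)=0$. Moreover, $\Gamma(\cY_I,\cO(\mu))$ is $R$ for $\mu=0$, and vanishes for other $I$-dominant $\mu$.
\end{prop}

\begin{proof}
We omit the subscript $I$ from groups and Lie algebras. Choose a cocharacter of $\ld T$ that is positive on $\fl/\fb$, and also on $-\mu$ if $\mu\neq0$. The \emph{weights} of a complex of $\ld T$-modules are the weights of this cocharacter on its cohomology. A superscript $0$ denotes the part of weight zero.

Let $\cB$ be the derived Grothendieck--Springer fiber over the origin, modulo $\ld T$. Restricting the first factor to the origin gives a functor $\Coh(\cZ_I)\to\Coh(\cB)$ that commutes with right convolution. For $\cF\in\Coh(\cB)$ and $y\in W_I$, let $\cF_y$ be the $!$-fiber of $\cF$ at the fixed point $y$.

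\step{1}
Suppose that $y<ys$, and that $\cF_y$ and $\cF_{ys}$ have weights $\geq0$. Let $C$ be the derived fiber of $p$ through $y$ and $ys$. It is the derived zero locus of the zero vector field on $\bP^1$. Let $\beta>0$ be the weight of the tangent line at $y$, and let $\cG$ be the $!$-restriction of $\cF$ to $C$. By base change,
\[
(\cF*\Xi_s)_y=(\cF*\Xi_s)_{ys}=\Gamma(C,\cG).
\]

The sections of $\cG$ supported at $y$ have an increasing filtration that starts with $\cF_y$. The later graded pieces are shifts of $\cF_y$ with weights raised by positive multiples of $\beta$.

The complement of $y$ is $\Spec k[z,\epsilon]$, where $\epsilon$ has degree $-1$ and both variables have weight $\beta$. Let $N$ be the complex of sections of $\cG$ on it. The derived quotient $N/z$ is $\Hom_{k[z,\epsilon]}(k[\epsilon],N)[1]$ with weights raised by $\beta$. So it is an extension of $\cF_{ys}$ and of $\cF_{ys}[1]$ with weights raised by $\beta$. Each $H^i(N)$ is finitely generated over $k[z]$, and $H^i(N)/z$ embeds in $H^i(N/z)$. By the graded Nakayama lemma, $N$ has weights $\geq0$, and then $N^0=\cF_{ys}^0$.

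Thus $\Gamma(C,\cG)$ has weights $\geq0$, and there is an exact triangle
\[
\cF_y^0\to\Gamma(C,\cG)^0\to\cF_{ys}^0
\]
whose first map is induced by $\one\to\Xi_s$. It follows that the $!$-fibers of $\cF*T_s$ at $y$ and $ys$ have weights $\geq0$, and that $(\cF*T_s)^0_y=\cF^0_{ys}$. Moreover, $(\cF*T_s)^0_{ys}=0$ if $\cF_y^0=\cF_{ys}^0=0$.

\step{2}
The unit restricts to the skyscraper at $1\in\cB$. Its $!$-fiber there is $\on{Sym}(\fl/\fb[-1]\oplus\fl/\fb[-2])$, which has weights $\geq0$ and weight zero part $k$. Apply Step 1 along a reduced word for $w$. We find that $(T_w)_y$ has weights $\geq0$ for all $y$, and that $(T_w)^0_y=0$ unless $y=w$.

\step{3}
Regard $N_w=\Delta^!T_w$ as a complex of $B$-equivariant modules over the ring of functions on $\fb$. Its cohomology modules are finitely generated and equivariant for dilations. Its derived fiber at the origin is $(T_w)_1$. The linear coordinates on $\fb$ have weights $\geq0$. Applying the graded Nakayama lemma to one coordinate at a time, we see that $N_w$ has weights $>0$ for $w\neq1$. The same argument shows that the cone of $\cO\to N_1$ has weights $>0$.

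Finally, $\Hom(\one,\theta_\mu T_w)$ is the $\ld T$-invariant part of the Lie algebra cohomology $C^*(\fn,N_w\otimes k_{-\mu})$, where $\fn$ is the nilradical of $\fb$. Since $\fn^*$ has positive weights, the first two assertions follow. The last one follows in the same way with $\cO$ in place of $N_w$.
\end{proof}

\begin{cor}\label{c:vanish}
In $\Coh(\cZ_I)$ we have $\Hom(\one,\nabla_w)=0$ for $1\neq w\in\bW_I$.
\end{cor}

\begin{proof}
For $w\in W_I$ this is the proposition. Otherwise, \eqref{eq:nabla} shows that $\nabla_w$ is conjugate to $\theta_\mu T_z^{-1}T_y$ with $\mu\neq0$ dominant. By \eqref{eq:tilt}, $T_z^{-1}T_y$ lies in the subcategory generated by the $T_{w'}$ with $w'\in W_I$.
\end{proof}

\section{Logarithmic connections}\label{s:conn}

\subsection{}

In this section we define $\Coh(\cZ)$ and prove the following.

\begin{thm}\label{t:spec}
The category $\Coh(\cZ)$ is an extended Hecke category. For spherical $J$, the category $\Coh(\cZ_J)$ is a Hecke category of type $J$.
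\end{thm}

We write the proof for $\cZ$. The proof for $\cZ_J$ is obtained by replacing $\ld G(K)$ with $L_J$ throughout and omitting $\ld\Omega$. In that case \S\ref{ss:coh} is not needed.

We use two results of Raskin \cite[Cor. 3.9.3, Prop. 4.2.1]{Ras}. The stack $t^{-1}\ld\fg[[t]]dt/\ld G(O)$ is 1-affine, and its category of quasi-coherent sheaves is compactly generated by the vector bundles coming from representations of $\ld G$. Since $\cY$ is projective over this stack, $\cY$ is 1-affine and $\QCoh(\cY)$ is compactly generated by the $\cO(\mu)$.\footnote{The first version of \cite{Ras} also asserts that $\LocSys$ is 1-affine, while the revised version makes a weaker claim. We use neither statement.}

\subsection{Coherent sheaves on $\cZ$}\label{ss:coh}

The stack $\cZ$ is the quotient by $\ld\Iw$ of the locus of pairs $(\xi,g)\in\ld\fii\times\ld G(K)/\ld\Iw$ with $g^{-1}\cdot\xi\in\ld\fii$. Restrict $g$ to an invariant projective subscheme. Then $g^{-1}\cdot\xi$ defines a section of a vector bundle with fiber $t^{-N}\ld\fii/\ld\fii$, for $N$ large. The derived zero loci give a presentation $\cZ=\colim_n\cZ_n$ under closed embeddings.

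Each $\cZ_n$ is projective over $\cY$ and has bounded structure sheaf. Its equations involve finitely many coefficients of $\xi$. So it is obtained by flat base change from algebraic stacks of finite type, along the maps from $\cY$ to its truncations modulo powers of $t$. Let $\Coh(\cZ_n)$ be the category of bounded complexes with finitely presented cohomology. It is the colimit of the corresponding categories for these finite type models. Put
\[
\Coh(\cZ)=\colim_n\Coh(\cZ_n),\qquad\IndCoh(\cZ)=\Ind(\Coh(\cZ)),\qquad\cQ=\colim_n\QCoh(\cZ_n).
\]
The transition functors are pushforwards, and the last colimit is in cocomplete categories. It is the category denoted $\QCoh_{\mathrm{co}}$ in \cite{GLC2}.

The functor $\Coh(\cZ)\to\cQ$ is fully faithful. Indeed, $\cQ$ is also the limit of the $\QCoh(\cZ_n)$ under the right adjoints $i^!$. These functors, like $\Hom$ out of a coherent object, commute with filtered colimits that are uniformly bounded below. So the image of $\cF\in\Coh(\cZ_n)$ has $n$th component $\colim_m i_{nm}^!i_{nm,*}\cF$, which gives the claim.

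We next describe convolution. For a quasi-compact separated schematic map, pushforward of sheaves of categories is both left and right adjoint to pullback, and it commutes with base change. This follows from 1-affineness and rigidity for schemes \cite{Gai}. The map $\pi:\cY\to\LocSys$ is ind-schematic. Passing to the colimit, $\pi^*$ has a left adjoint $\pi_\sharp$ that commutes with base change. Since $\cY$ is 1-affine,
\begin{equation}\label{eq:Q}
\End(\pi_\sharp\QCoh_{/\cY})=\Gamma(\cY,\pi^*\pi_\sharp\QCoh_{/\cY})=\cQ.
\end{equation}
This makes $\cQ$ a monoidal category, whose product is the usual convolution. It acts on $\Gamma(\cY,\pi^*\sC)$ for every sheaf of categories $\sC$ on $\LocSys$. In particular, it acts on $\QCoh(\cY\times_{\LocSys}\cS)$ for every prestack $\cS$ over $\LocSys$.

\subsection{Braids}

Let $\mathbf P_I=L_I\ltimes\mathbf U_I$ be the parahoric of $I$, with Lie algebra $\fp_I=\fl_I\oplus\fu_I$. Put $\cP_I=\fp_I/\mathbf P_I$. The map $\cP_I\to\fl_I/L_I$ is flat, and $\cY$ is the pullback of $\cY_I$ along it. So we have a flat map and a closed embedding
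\[
\cZ_I\xleftarrow{\ q\ }\cY\times_{\cP_I}\cY\xrightarrow{\ i\ }\cZ.
\]
The functor $\iota_I=i_*q^*:\QCoh(\cZ_I)\to\cQ$ is monoidal. In terms of \eqref{eq:Q}, it is induced by pullback of sheaves of categories to $\cP_I$, followed by $\sharp$-pushforward. It is $t$-exact on coherent objects.

For $s\in I$, the object $\iota_I(T_s)$ is the structure sheaf of the closure of the locus of relative position $s$, and $\iota_I(\theta_\mu)=\cO_\Delta(\mu)$. These do not depend on $I$. Each relation of $\bB_S$ involves a single spherical subset, so Theorem \ref{t:BR} defines braids for $\bB_S$. Each $\omega\in\ld\Omega$ gives an automorphism of $\cY$ over $\LocSys$, and the structure sheaves of the graphs extend the braids to $\bB$. Axiom (H2) follows from \S\ref{ss:BR}.

\begin{lem}
The braids lie in $\Coh(\cZ)$ and generate it. In particular, $\Coh(\cZ)$ is a monoidal subcategory of $\cQ$, and (H3) holds.
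\end{lem}

\begin{proof}
Convolution with $\Xi_s$ is $p^*p_*$, where $p$ is a base change of $\cY\to\cP_{\{s\}}$. This map is proper, finitely presented and of finite Tor dimension. So $\Xi_s$ preserves $\Coh(\cZ)$, and hence so do all braids.

The reduced locus of relative position $w\in\ld W$ is $(\ld\fii\cap w\cdot\ld\fii)/(\ld\Iw\cap w\ld\Iw w^{-1})$. This is an affine space modulo an extension of $\ld T$ by a prounipotent group. On each finite type model of it, the $\cO(\mu)$ generate the coherent category.

The object $T_w$ is supported over the closure of the Schubert cell of $w$. Over the cell itself the Bott--Samelson map is an isomorphism. There $T_w$ is the structure sheaf of a derived locus given by $\ell(w)$ equations in $\ld\fii$, whose classical part is $\ld\fii\cap w\cdot\ld\fii$. As this has codimension $\ell(w)$, the locus is classical. So the $T_w\theta_\mu$ restrict to the above generators. D\'evissage on the finite type models finishes the proof.
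\end{proof}

\subsection{Away from the resonances}

Let $R_I$ be the localization of $R$ at all affine roots outside $\Phi_I$. This set of roots is $W_I$-stable, so the localization also makes sense for $\fl_I/L_I$ and $\cP_I$.

\begin{prop}\label{p:nonres}
After this localization, $\cP_I\to\fl_I/L_I$ and $\cY\to\cY_I$ are isomorphisms. For $\cF,\cG\in\Coh(\cZ_I)$, the map
\[
R_I\otimes_R\Hom(\cF,\cG)\to R_I\otimes_R\Hom(\iota_I\cF,\iota_I\cG)
\]
is an isomorphism.
\end{prop}

\begin{proof}
We localize all stacks without changing the notation. Localization commutes with $\Hom$ between coherent objects.

Give $\ld\fg((t))$ the Moy--Prasad filtration of a point in the facet of $I$. For $\xi\in\fp_I$, the operator $t\partial_t+\on{ad}_\xi$ preserves this filtration. On a graded piece other than $\fl_I$, its determinant is a product of nonzero integers and of affine roots outside $\Phi_I$, evaluated on the semisimple part of the image of $\xi$ in $\fl_I$. So it is invertible on those pieces.

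\step{1}
To leading order, the gauge action of $\exp(\eta)$ adds $-(t\partial_t+\on{ad}_\xi)\eta$ to $\xi$. By successive approximation, the action map $\mathbf U_I\times\fl_I\to\fp_I$ is an isomorphism. This proves the first assertion. In particular, $q$ is an isomorphism, and the $\cZ_n$ are now Noetherian algebraic stacks.

\step{2}
The stack $\cP_I\times_{\LocSys}\cP_I$ is the quotient by $\mathbf P_I$ of the zero locus of
\[
(\xi,g)\mapsto g^{-1}\cdot\xi\bmod\fp_I
\]
on $\fp_I\times\ld G(K)/\mathbf P_I$. The derivative in $g$ at $g=1$ is $t\partial_t+\on{ad}_\xi$, acting on $\ld\fg((t))/\fp_I$. It is invertible. By the formal inverse function theorem, the formal completion of the zero locus along $g=1$ is the locus $g=1$ itself. After base change, this says that $i$ identifies its source with the formal completion of $\cZ$ along its image.

Morphisms between coherent complexes supported on a closed subset of a Noetherian scheme are computed on its formal completion \cite[\S7.4]{GR}. Working locally, we deduce that $\cG\to\colim_ni_n^!i_{n,*}\cG$ is an isomorphism, where $i_n$ is the embedding into $\cZ_n$. This proves the second assertion.
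\end{proof}

Conjugation by a braid $b$ acts on the image of $R\to\End(\one)$ by $\bar b$, as one sees on generators. So the cone of this map has $\ld W$-stable support. By Propositions \ref{p:weights} and \ref{p:nonres}, the support misses every $\Spec(R_I)$. Every point of $\fh$ is conjugate to a point of one of these, so $\End(\one)=R$.

\subsection{Verification of (H4)}

The vanishing in (H4) follows from Corollary \ref{c:vanish} and Proposition \ref{p:nonres}. For the bound on degrees, write $\nabla_w=T_y\theta_\mu T_z^{-1}$. By duality, the fiber of $\Hom(\one,\nabla_w)$ at $\lambda$ is
\[
\Hom(T_z,\,k_\lambda*T_y\theta_\mu).
\]
Both arguments are coherent sheaves in degree $0$, since $T_y$ is flat over $R$ and $\iota_I$ is $t$-exact. So the complex lies in degrees $\geq0$.

\subsection{The Kostant slice}\label{ss:kostant}

Let $e\in\ld\fii$ and the lift of $\ld\Omega$ be as in Lemma \ref{l:cyclic}. Let $\ld\bN^-\subset\ld G[t^{-1}]$ be the preimage of the opposite maximal unipotent subgroup, and put $\fb^-=\fh\oplus\on{Lie}(\ld\bN^-)$. The gauge action of $\ld\bN^-\rtimes\ld\Omega$ preserves $e+\fb^-$. Let $\cS$ be the quotient, which maps to $\LocSys$.

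\begin{lem}
The projection $\cY\times_{\LocSys}\cS\to\fh$ is an isomorphism.
\end{lem}

\begin{proof}
The fiber product maps to $\ld\Iw\backslash\ld G(K)/(\ld\bN^-\rtimes\ld\Omega)$. A geometric point over the Birkhoff stratum of $w$ gives an element of $(w^{-1}\cdot\ld\fii)\cap(e+\fb^-)$. Then $w$ keeps all simple affine roots positive, so $\ell(w)=0$. Thus the map factors through the open stratum, which is a point. Over that point, the fiber product is the intersection of $\ld\fii$ and $e+\fb^-$ in $\ld\fg((t))$. This intersection is transverse and equals $e+\fh$.
\end{proof}

So $\cQ$ acts on $R\Mod$, and this defines $\bV$. It is the identity on $R$, and the $\theta_\mu$ and $\omega$ act $t$-exactly. Remark \ref{r:h1} gives (H1). This completes the proof of Theorem \ref{t:spec}.

\section{Conclusion of the proof of the main theorem}\label{s:finale}

\subsection{}\label{ss:reduction}

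Part (1) of the main theorem follows from Theorems \ref{t:aut} and \ref{t:spec} and Corollary \ref{c:unique}. From now on we identify $\cH$ with $\IndCoh(\cZ)$, compatibly with $\bV$ and with the braids.

The following reduction is used twice. By the Cousin resolution, a continuous functor on $\cH$ kills $\cF$ if it kills $e_x\cF e_{x'}$ for all geometric points $x$ and $x'$. This object is zero unless $x$ and $x'$ are $\ld W$-conjugate. After multiplying on both sides by elements $T_w^{\pm1}$, we may assume that $x=x'$ has stabilizer $W_I$. By Lemma \ref{l:local}, $\iota_I$ then identifies $e_x\cH e_x$ with $e_x\IndCoh(\cZ_I)e_x$.

\subsection{Whittaker models}

Let $\cK\subset\cH$ be the cocomplete subcategory generated by the $T_w$ with $w\in\ld W$. By (H2), it is monoidal and contains the $T_w^{-1}$. It acts on $R\Mod$ through $\bV$. Part (2) of the main theorem follows from the next two results.

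\begin{lem}
There is an equivalence $\Wh\simeq\sP\otimes_\cK R\Mod$. Hence $\Wh$ has depth zero, and $\Wh^\natural\simeq\cH\otimes_\cK R\Mod$.
\end{lem}

\begin{proof}
We first show that $\cK$ is the subcategory of objects supported on $G(O)$. That subcategory is generated by the $f(w)$ with $w\in\ld W$, and contains their inverses. It contains $\omega=f(\omega^{-1})^{-1}$. It also contains $T_s=f(g)f(sg)^{-1}$, where $g\in W$ is chosen with $\alpha_s(gu_0)>0$. Conversely, $f(w)=\ld E(w,wu_0)$ is a product of some $\omega$ and of objects $\ld E(s,u)$ with $u\in Wu_0$. Since $|\alpha_s(u)|<1$, each of these is $T_s^{\pm1}$.

Thus $\cK=D(N\backslash G/N)^{T\times T,w}$, where $N$ is the unipotent radical of $B$. By the main theorem of \cite{BGO}, the bimodule $D(G/N)^{T,w}$ is a Morita equivalence between $D(G)$ and $\cK$. So
\[
D(G/N^-,\psi)=D(G/N)^{T,w}\otimes_\cK D(N\backslash G/N^-,\psi)^{T,w}.
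\]
Restriction from $G(K)/(\bN^-\rtimes\Omega)$ to $G(O)/N^-$ gives a $\cK$-linear functor from the module of \S\ref{ss:soergel} to the last factor. It is an equivalence, since both categories are $D(T)^{T,w}$ by restriction to the open stratum. Inducing from $G(O)$ to $G(K)$ gives the lemma.
\end{proof}

\begin{prop}
There is an $\cH$-linear equivalence $\cH\otimes_\cK R\Mod\simeq\QCoh(\cY)$.
\end{prop}

\begin{proof}
\step{1}
Each projection $Z_s\to\cY_{\{s\}}$ is the blow-up of a smooth center of codimension two. So $T_s*\cO_\cY\simeq\cO_\cY$, and then $T_w*\cO_\cY\simeq\cO_\cY$ for all $w\in\ld W$. It follows that the cone of $R\to\End(\cO_\cY)$ has $\ld W$-stable support. By Propositions \ref{p:weights} and \ref{p:nonres}, this cone vanishes.

So $\cO_\cY$ generates a copy of $R\Mod$ in $\QCoh(\cY)$ that is stable under $\cK$. Pullback to $\cY\times_{\LocSys}\cS=\fh$ is $\cH$-linear and restricts to an equivalence on this subcategory. Therefore $\cK$ acts on the subcategory through $\bV$. We obtain an $\cH$-linear functor
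\[
\Theta:\cH\otimes_\cK R\Mod\to\QCoh(\cY),\qquad m\coloneqq\one\otimes R\mapsto\cO_\cY.
\]

\step{2}
Since $\cK$ is generated by invertible objects, the continuous right adjoint $\on{pr}:\cH\to\cK$ of the inclusion is $\cK$-bilinear. So $\Hom(m,\cF*m)=\bV(\on{pr}\cF)$, and the translates of $m$ by braids are compact generators. Their images under $\Theta$ are compact, and they include the generators $\cO(\mu)$. It therefore suffices to show that
\begin{equation}\label{eq:whit}
\Hom(m,\cF*m)\to\Gamma(\cY,\cF*\cO_\cY)
\end{equation}
is an isomorphism for all $\cF\in\cH$.

\step{3}
This holds for $\cF\in\cK$. The condition is stable under colimits. It is also stable under multiplication by $T_w^{\pm1}$ on either side, since these fix $m$ and $\cO_\cY$. By \S\ref{ss:reduction} and \eqref{eq:nabla}, we may assume that $\cF=e_x\theta_\mu$, where $x$ has stabilizer $W_I$ and $\mu\neq0$ is $I$-dominant.

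The target of \eqref{eq:whit} then vanishes by Propositions \ref{p:weights} and \ref{p:nonres}. For the source, note that $\Hom(T_w^{-1},\cF)=\Hom(\one,e_x\theta_\mu T_w)$. This vanishes for $w\notin W_I$ by supports, and for $w\in W_I$ by the same two propositions. So $\on{pr}\cF=0$.
\end{proof}

\subsection{Sheaves of categories}

\begin{lem}\label{l:shvcat}
The functor $\sC\mapsto\Gamma(\cY,\pi^*\sC)$ is an equivalence $\ShvCat_{/\LocSys^{rs}}\simeq\cQ\Mod$.
\end{lem}

\begin{proof}
The calculation \eqref{eq:Q} is unchanged if $\LocSys$ is replaced by $\LocSys^{rs}$. Our functor commutes with colimits and tensor products, and it is corepresented by $\pi_\sharp\QCoh_{/\cY}$. By Barr--Beck and 1-affineness of $\cY$, it suffices to show that $\pi^*\sC=0$ implies $\sC=0$.

Let $X$ be an affine derived scheme over $\LocSys^{rs}$. Locally, its structure map lifts to $U=t^{-r}\ld\fg[[t]]$ for some $r$. As in \S\ref{ss:coh}, $U\times_{\LocSys}\cY$ is an increasing union of projective $U$-schemes $U_n$. Each is the pullback of a projective scheme $U_n'$ over a finite-dimensional quotient $U'$ of $U$. The images of the $U_n$ are constructible, and they cover the image of $X$. By compactness of the constructible topology, the image of a single $U_n$ does.

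Choose finitely many equations for the image of $U_n'$ in $U'$. They are nilpotent on $X$. So $X$ maps to the derived zero locus $Y'\subset U'$ of suitable powers of them, and it suffices to show that $\sC$ vanishes on $Y=U\times_{U'}Y'$. Each geometric point of $Y'$ lifts to $U'_n$, so $\sC$ vanishes on the geometric fibers of $Y\to Y'$. Since $Y'$ is Noetherian with bounded structure sheaf, its residue fields generate $\QCoh(Y')$. Thus $\sC$ vanishes on $Y$.
\end{proof}

\subsection{Temperedness}

Each $\QCoh(\cZ_n)$ is compactly generated by perfect complexes, because $\cZ_n$ is projective over $\cY$. Perfect complexes are coherent, so $\QCoh(\cZ_n)$ is a quotient of $\Ind(\Coh(\cZ_n))$. Passing to the colimit, the monoidal functor $\Psi:\cH\to\cQ$ is a quotient functor. Hence $\cQ\Mod$ is the full subcategory of $\cH\Mod$ consisting of the modules on which $\on{Ker}(\Psi)$ acts by zero.

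\begin{lem}\label{l:ann}
The kernel of $\Psi$ consists of the objects that act by zero on $\QCoh(\cY)$.
\end{lem}

\begin{proof}
The action factors through $\Psi$, which gives one inclusion. Both classes of objects are two-sided ideals. So for the other inclusion, \S\ref{ss:reduction} lets us assume that our object is $\iota_I(\cF)$ with $\cF\in e_x\IndCoh(\cZ_I)e_x$.

By Proposition \ref{p:nonres}, $e_x\QCoh(\cY)=e_x\QCoh(\cY_I)$. So $\cF$ acts by zero on $\QCoh(\cY_I)$. This means that the image of $\cF$ in $\QCoh(\cZ_I)$ has vanishing pushforward to $\cY_I\times\cY_I$. The map $\cZ_I\to\cY_I\times\cY_I$ is affine, so that image is zero. Hence $\Psi(\iota_I\cF)=0$.
\end{proof}

By part (2) and Lemma \ref{l:ann}, a depth zero category $\sC$ is tempered if and only if $\sC^\natural$ is a $\cQ$-module. Lemma \ref{l:shvcat} now identifies tempered depth zero categories with $\ShvCat_{/\LocSys^{rs}}$. Both $\Wh$ and $\QCoh_{/\LocSys^{rs}}$ correspond to $\QCoh(\cY)$. Comparing their endomorphism categories gives
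\[
D(\Iw^-,\psi\backslash G(K)/\Iw^-,\psi)\simeq\QCoh(\LocSys^{rs}).
\]
This proves part (3), and completes the proof of the main theorem.

\end{document}
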